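\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Ball quotients covered by curves of small degree]{Finiteness of ball quotients covered by curves of small degree}
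\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem for lattices in $PU(n,1)$, $n\geq 2$, which requires neither arithmeticity nor a bound on the covolume. If the number of non-compact Galois conjugates is bounded, then the ball quotients covered by curves of bounded degree form finitely many commensurability classes. This applies to quotients fibered by curves of a given topological type, and to orbifolds with a large enough density of mirrors. We also show that two incommensurable lattices in $PU(2,1)$ can have a Zariski dense intersection. This happens for two of the orbifold structures related to $\PP(1,3,8)$.
\newline $2020$ MSC: 22E40 (14D07 14G35 32Q45)
\end{abstract}

\maketitle

\section{Introduction.}

Let $B$ be the unit ball of $\CC^n$, $n\geq2$, let $\G$ be a lattice in $G=PU(n,1)$, possibly with torsion and cusps, and let $X=B/\G$. It is not known, for any $n\geq 2$, whether the non-arithmetic lattices form finitely or infinitely many commensurability classes (see \cite[Question 3.6]{Fisher}). For $n=2$, the work of Deligne and Mostow \cite{DM} and of Deraux, Parker and Paupert \cite{DPP} gives $22$ classes, and Yu \cite{Yu} recently found a further example. Two classes for $n=3$ appear in \cite{DM,Deraux3}.

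When these quotients have been identified, they have turned out to be very simple varieties. Koziarz, Rito and Roulleau \cite{KRR} show for instance that the orbifolds studied by Deraux in \cite{Deraux} are carried by birational transforms of $\PP(1,3,8)$, and that they can be recovered from four plane conics. One would like to know whether more complicated branch divisors on simple varieties can produce infinitely many classes. Wang's theorem \cite{Wang}, which gives finiteness when the covolume is bounded, does not answer this, since the covolume grows with the branch divisor.

To state our results we need two notions. The \emph{degree} of an algebraic curve $C\subset X$ is $\int_C\omega$, where $\omega$ is the invariant K\"ahler form representing the orbifold canonical class $L$. The adjoint trace field $F=\QQ(\tr\Ad\G)$ is a totally real number field, and $\G$ defines an $F$-form of $G$. The \emph{non-arithmeticity index} $r(\G)$ (see \cite{DPP}) is the number of embeddings $F\to\RR$, other than the identity, at which this form is non-compact. It vanishes exactly when $\G$ is arithmetic.

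\begin{thmx}\label{thm:A}
Fix $n\geq2$, $r\geq0$ and $c>0$. The lattices $\G\subset PU(n,1)$ with $r(\G)\leq r$, and such that the curves of degree at most $c$ are Zariski dense in $B/\G$, form finitely many commensurability classes.
\end{thmx}

By the Schwarz lemma, a smooth curve $C$ mapping birationally onto its image in the complement of the orbifold locus has degree at most $\frac{n+1}{2}|\chi(C)|$. So Theorem \ref{thm:A} applies to ball quotients fibered by curves of a given topological type. It applies in particular to all the orbifold structures on ruled surfaces whose orbifold locus and boundary meet a general ruling in a bounded number of points. The genus of the base, the number of singular fibers and the weights are arbitrary. One cannot expect finitely many lattices, because \'etale base change does not alter the fibers.

The hypothesis on curves can often be read on the branch divisor. Let $M_i\subset X$ be the mirrors, let $m_i$ be their weights, and put $\Delta=\sum(1-\frac1{m_i})M_i$. We call
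\[
\delta(\G)=\frac{\Delta\cdot L^{n-1}}{L^n}
\]
the \emph{density of mirrors}. As an example, the mirror $M$ in $\PP(1,3,8)$ has class $-2K$, so that the orbifold of weight $3$ has $L=-\frac13K$ and $\delta=4$.

\begin{thmx}\label{thm:B}
Fix $n\geq2$, $r\geq0$ and $\varepsilon>0$. The lattices $\G\subset PU(n,1)$ with $r(\G)\leq r$ and $\delta(\G)\geq1+\varepsilon$ form finitely many commensurability classes.
\end{thmx}

These theorems do not settle the finiteness problem. We have not been able to remove the bound on $r(\G)$, nor to treat all uniruled quotients. What they show is that in an infinite family of pairwise incommensurable examples of either kind, the non-arithmeticity index must tend to infinity.

The closest earlier results concern arithmetic hyperbolic $3$-manifolds fibering over the circle with a given fiber. They are due to Bowditch, Maclachlan and Reid \cite{BMR}, Biringer and Souto \cite{BiS}, and Cheetham-West, Lee and Miller \cite{CLM}. We borrow from this work the idea of recovering a lattice from a fiber group. The use of Breuillard's height gap to bound the degree of a trace field comes from Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}; see \cite{BCDT} for semi-arithmetic Fuchsian groups. Here arithmeticity is replaced by the variations of Hodge structure of Baldi and Ullmo \cite{BU}, which we use in the manner of the finiteness theorems of Faltings \cite{Faltings} and Deligne \cite{Deligne}. The passage from mirrors to rational curves is that of Gritsenko and Hulek \cite{GH}, and finiteness statements related to Theorem \ref{thm:B} were obtained for arithmetic groups by Ma \cite{Ma} and Maeda \cite{Maeda}.

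In the proof of Theorem \ref{thm:A}, the class of $\G$ is recovered from a Zariski dense subgroup which is virtually normal. For arithmetic lattices Zariski density alone is enough, and this is how Gromov and Piatetski-Shapiro \cite{GPS} detect non-arithmetic real hyperbolic lattices. The question whether two lattices in $PU(n,1)$ with Zariski dense intersection must be commensurable is not ours. We recall it from the discussions of their construction by Fisher and his coauthors (see \cite{Fisher,BFMS}). The answer is no.

\begin{thmx}\label{thm:C}
(a) A non-uniform lattice $\G\subset PU(n,1)$, $n\geq2$, is non-arithmetic if and only if there is $g\in PU(n,1)$ such that $\G\cap g\G g^{-1}$ is Zariski dense and has infinite index in $\G$.

(b) The incommensurable lattices $\mathcal S(3,\s_1)$ and $\mathcal S(6,\s_1)$ have conjugates in $PU(2,1)$ whose intersection is Zariski dense.
\end{thmx}

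The two lattices in (b) uniformise the orbifolds of weights $3$ and $6$ in \cite{Deraux,KRR}.

The paper is organised as follows. Section 2 collects the facts we need on Galois conjugates of lattices. In section 3 we attach a subgroup to a covering family of curves and bound the degree of the trace field. Sections 4 and 5 show that this subgroup has finitely many possibilities, in the cocompact and the non-uniform case respectively. Theorems \ref{thm:A} and \ref{thm:B} are deduced in section 6. Section 7 contains the proof of Theorem \ref{thm:C}.

Distances are measured with the metric $\omega$. Commensurability classes of lattices are taken up to conjugation in $G$. In sections 3 to 6, a quantity is called \emph{bounded} if it has an upper bound depending only on $n$, $r$ and $c$, and a \emph{finite list} depends only on these three numbers.

\section{Galois conjugates of a lattice}

Let $\tilde\G$ be the preimage of $\G$ in $SU(n,1)$ and let $V=\CC^{n+1}$ be its standard representation. For $\s\in\mathrm{Aut}(\CC)$, we denote the conjugate representation by $V^\s$. We write $\lie$ for the Lie algebra of $G$, $m=n^2+2n$ for its dimension, and $d=[F:\QQ]$.

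The following is due to Baldi and Ullmo \cite[Theorem 1.3.1 and its proof]{BU}. It rests on the work of Simpson and on the integrality theorem of Esnault and Groechenig \cite{EG}.

\begin{thm}\label{thm:BU}
The field $F$ is a totally real number field. The group $\Ad\G$ preserves an $F$-form $\lie_F$ of $\lie$ and a $\ZZ$-lattice in $\lie_F$. Each $V^\s$ underlies a $\tilde\G$-equivariant polarised complex variation of Hodge structure on $B$.
\end{thm}

In \cite{BU} the lattices are torsion-free. The general case follows because $F$ and $\lie_F$ are commensurability invariants, and because a polarisable variation on an irreducible local system over a smooth algebraic variety is unique up to a shift of the degrees \cite{Deligne}.

Together with the Mostow--Vinberg criterion, Theorem \ref{thm:BU} shows that $\G$ is arithmetic if and only if $r(\G)=0$. If $\G$ is non-uniform, then it contains non-trivial unipotent elements, so that $r(\G)=d-1$.

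We regard $\G$ as a subgroup of $GL_{md}(\ZZ)$ and denote by $P_\g\in\ZZ[T]$ the characteristic polynomial of $\g\in\G$.

\begin{lem}\label{lem:schwarz}
There is a constant $A=A(n)$ such that every root $\lambda$ of $P_\g$ satisfies
\[
\bigl|\log|\lambda|\bigr|\leq A\,\dist(x,\g x)\quad\text{for all }x\in B.
\]
In particular, once $d$ and $\dist(x,\g x)$ are bounded above, there are finitely many possibilities for $P_\g$.
\end{lem}

\begin{proof}
The Hodge metric of $V^\s$ gives an equivariant map from $B$ to the symmetric space of $SL_{n+1}(\CC)$. A period domain has negative holomorphic sectional curvature in the horizontal directions \cite{GS}. The Ahlfors--Schwarz lemma, applied on each complex geodesic of $B$, shows that this map is Lipschitz, with a constant depending only on the Hodge numbers. Since $V^\s$ is irreducible, its Hodge degrees are consecutive. Up to a shift there are therefore finitely many possible Hodge numbers for a given $n$. This gives the estimate for the eigenvalues on $V^\s$ of a lift of $\g$, and the roots of $P_\g$ are quotients of two such eigenvalues.
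\end{proof}

\begin{lem}\label{lem:neat}
The group $\G$ has a torsion-free subgroup of index at most $3^{(md)^2}$ whose parabolic elements are unipotent.
\end{lem}

\begin{proof}
The kernel of reduction modulo $3$ in $GL_{md}(\ZZ)$ is torsion-free, and no element of it has a non-trivial root of unity as an eigenvalue. If $\g$ is parabolic, then $\inf_x\dist(x,\g x)=0$. By Lemma \ref{lem:schwarz} and Kronecker's theorem, the roots of $P_\g$ are roots of unity.
\end{proof}

For every $\G$, adding the cusps to $X$ gives a normal projective variety $X^*$. The class $L$ extends to an ample $\QQ$-divisor on $X^*$, and the degree of a curve is the intersection number of its closure with $L$. For a group as in Lemma \ref{lem:neat} there is also a smooth projective toroidal compactification $Y$. Its boundary $D$ is a disjoint union of Abelian varieties, and $L$ pulls back to $K_Y+D$ (see \cite{Mok}).

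\section{Covering families of curves and the trace field}

Suppose that the curves of degree at most $c$ are Zariski dense in $X$. They lie in finitely many components of the Chow variety of $X^*$. Hence there is an irreducible family of irreducible curves of degree at most $c$ whose members cover a Zariski open subset of $X$. We call it a \emph{covering family}.

\subsection{The degree of the trace field}

\begin{lem}\label{lem:short}
There are a point $x\in B$ and a number $R\leq A'\log(2+c)$, with $A'=A'(n)$, such that the set
\[
\Sigma=\{\g\in\G:\ \dist(x,\g x)\leq 2R\}
\]
generates a group which is not virtually solvable.
\end{lem}

\begin{proof}
By the Kazhdan--Margulis theorem, there is $\mu=\mu(n)\in(0,1]$ such that the points $x\in B$ with $\dist(x,\g x)>2\mu$ for all $\g\neq1$ form a non-empty open set. Choose such a point whose image $\bar x\in X$ lies on a member $C$ of the covering family. Let $a(t)$ be the area of the part of $C$ at distance less than $t$ from $\bar x$. The monotonicity formula gives $a(1)\geq\pi\mu^2$.

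Let $R\geq 1$ be an integer, and suppose that the group $H$ generated by $\Sigma$ is virtually solvable. Then $H$ preserves a point of $B$, a point of $\partial B$, or a pair of points of $\partial B$. In each case $\omega=d\alpha$ for an $H$-invariant $1$-form $\alpha$ with $|\alpha|\leq\kappa=\kappa(n)$. Indeed, one takes $\alpha=d^c\phi$, where the potential $\phi$ is a suitable multiple of $-\log(1-|z|^2)$ in coordinates centered at the fixed point, of a Busemann function, or of the sum of two Busemann functions. These functions have bounded gradient, and $H$ changes them by additive constants.

An element of $\G$ identifying two points of the ball of center $x$ and radius $R$ belongs to $H$. So $\alpha$ descends to the ball of center $\bar x$ and radius $R$ in the orbifold $X$. For $1\leq t\leq R-1$, let $\psi$ be the function of the distance to $\bar x$ which equals $1$ on $[0,t]$, is linear on $[t,t+1]$, and vanishes afterwards. Stokes' formula gives
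\[
a(t)\leq\int_C\psi\,\omega=-\int_Cd\psi\wedge\alpha\leq\kappa\bigl(a(t+1)-a(t)\bigr).
\]
Therefore $c\geq a(R)\geq\pi\mu^2(1+1/\kappa)^{R-1}$. It suffices to take the least $R$ for which this inequality fails.
\end{proof}

We use the height gap in the following form, where $h$ is the absolute logarithmic Weil height.

\begin{thm}[Breuillard {\cite[\S1]{Breuillard}}]\label{thm:gap}
There are $\ell=\ell(m)$ and $\eta=\eta(m)>0$ with the following property. If a finite subset $\Sigma\ni1$ of $GL_m(\overline\QQ)$ generates a group which is not virtually solvable, then some product of $\ell$ elements of $\Sigma$ has an eigenvalue $\lambda$ with $h(\lambda)>\eta$.
\end{thm}

\begin{prop}\label{prop:degree}
If the curves of degree at most $c$ are Zariski dense in $X$, then
\[
[F:\QQ]\leq A''\,\bigl(r(\G)+1\bigr)\log(2+c),\qquad A''=A''(n).
\]
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:gap} to $\Ad\Sigma\subset GL_m(F)$, with $\Sigma$ as in Lemma \ref{lem:short}. We get $\g\in\G$ with $\dist(x,\g x)\leq2\ell R$, and an eigenvalue of $\Ad\g$ of height greater than $\eta$. The sum of the heights of the $m$ eigenvalues of $\Ad\g$ equals
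\[
\frac1d\sum_{P_\g(\lambda)=0}\log^+|\lambda|.
\]
The roots coming from the compact conjugates have modulus $1$. There remain $m(r(\G)+1)$ roots, and by Lemma \ref{lem:schwarz} each contributes at most $2A\ell R$ to the sum. Thus $\eta d\leq 2A\ell Rm(r(\G)+1)$.
\end{proof}

\subsection{The group of a covering family}

Assume now that $\G$ is torsion-free. Let $C$ be the normalisation of a general member of a covering family, and let $N\subset\G$ be the image of $\pi_1(C)$.

\begin{lem}\label{lem:normal}
The group $N$ is finitely generated, Zariski dense in $G$, and normalised by a subgroup of finite index in $\G$.
\end{lem}

\begin{proof}
Normalise the total space of the family and shrink its base. We obtain a topological fibration $\mathcal U\to S$ of smooth varieties with fiber $C$, and a dominant morphism $\mathcal U\to X$. The image of $\pi_1(C)$ is normal in $\pi_1(\mathcal U)$, and the image of $\pi_1(\mathcal U)$ has finite index in $\G$ (see \cite[Chapter 2]{KollarSh}).

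By Borel's density theorem, the Zariski closure of $N$ is then normal in the simple group $G$. If $N$ were trivial, then $C\to X$ would lift to $B$ and give a non-constant bounded holomorphic function on an algebraic curve. So $N$ is Zariski dense.
\end{proof}

\begin{lem}\label{lem:determine}
For $i=1,2$, let $\G_i$ be a lattice and let $N_i\subset\G_i$ have the three properties of Lemma \ref{lem:normal}. If $N_0=N_1\cap N_2$ has finite index in $N_1$ and $N_2$, then $\G_1$ and $\G_2$ are commensurable.
\end{lem}

\begin{proof}
The group $N_i$ has finitely many subgroups of a given index. Hence $N_0$ is normalised by a subgroup of finite index in $\G_i$. The identity component of the normaliser of $N_0$ in $G$ centralises the discrete group $N_0$, so it is trivial by Zariski density. The normaliser is thus a discrete group containing finite index subgroups of both lattices.
\end{proof}

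\section{The cocompact case}

\begin{prop}\label{prop:compact}
Suppose that $\G$ is cocompact and torsion-free, and that $d$ and the degree of $C$ are bounded. Then $N$ belongs to a finite list, up to conjugation in $G$.
\end{prop}

\begin{proof}
The translation length of $\g\in\G$ is determined by the eigenvalues of $\Ad\g$. By Lemma \ref{lem:schwarz}, finitely many lengths in $(0,1]$ can occur. So there is $s>0$, depending only on the bounds, such that the balls of radius $3s$ in $X$ are embedded.

Let $\nu:C\to X$ be the natural map. For $y\in C$, let $U_y(t)$ be the connected component containing $y$ of the preimage of the open ball of center $\nu(y)$ and radius $t$. By the monotonicity formula, $U_y(s)$ has area at least $\pi s^2$. A maximal family of disjoint sets $U_{y_1}(s),\dots,U_{y_q}(s)$ therefore has bounded cardinality $q$. By maximality, the sets $U_{y_j}(3s)$ cover $C$.

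Let $\tilde C\to C$ be the connected Galois cover with group $N$. It maps equivariantly to $B$, and it is trivial over each $U_{y_j}(3s)$. Lift these $q$ sets so that the union $\Omega$ of the lifts is connected. The image of $\Omega$ in $B$ has diameter at most $6qs$. Since the translates of $\Omega$ cover $\tilde C$, the elements $\g\in N$ with $\g\Omega\cap\Omega\neq\emptyset$ generate $N$. They move a point $x$ of the image of $\Omega$ by at most $12qs$. Their number is bounded, because the orbit $\G x$ is $6s$-separated.

Thus $N$ is the image of a homomorphism $\varphi$ from a free group of bounded rank to $G$, whose generators move $x$ by a bounded amount. The representation $\Ad\circ\varphi$ is absolutely irreducible, so it is determined up to isomorphism by the traces of a fixed finite set of words. By Lemma \ref{lem:schwarz}, these traces belong to a finite list. Finally, two Zariski dense homomorphisms to $G$ with isomorphic adjoint representations differ by an automorphism of $G$, and the inner automorphisms have index $2$.
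\end{proof}

\section{The non-uniform case and families of Abelian varieties}

When $X$ has cusps, the curve $C$ may run far into them, and the argument above gives no short generators. We shall instead map $C$ to a moduli space of Abelian varieties which does not depend on $\G$. In this section $\G$ is non-uniform and torsion-free, and its parabolic elements are unipotent.

\subsection{The Hodge numbers of the conjugates}

\begin{lem}\label{lem:weight}
For every $\s$, the variation of Hodge structure $V^\s$ has exactly two non-zero Hodge numbers, and they occur in consecutive degrees.
\end{lem}

\begin{proof}
The statement is insensitive to finite covers, so we may assume that $\G$ lifts to a neat subgroup of $SU(n,1)$. Let $D_0$ be a component of $D$ and let $\G_0$ be the corresponding cusp group, a lattice in a Heisenberg group. Let $Z$ be the logarithm of the monodromy of $V^\s$ around $D_0$. It has rank one and $Z^2=0$. Put
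\[
\Gr_{-1}=\im Z,\qquad \Gr_0=\ker Z/\im Z,\qquad \Gr_1=V^\s/\ker Z.
\]
The group $\G_0$ acts trivially on these three spaces. Its actions on $\coker Z$ and $\ker Z$ are given by homomorphisms
\[
\beta:\G_0\to\mathrm{Hom}(\Gr_1,\Gr_0),\qquad\beta':\G_0\to\mathrm{Hom}(\Gr_0,\Gr_{-1}),
\]
whose images span the target spaces over $\CC$. All these assertions are clear for $\s=\mathrm{id}$, and they are preserved by $\s$.

By Schmid's theorems \cite{Schmid}, the Hodge filtration $\mathcal F^\bullet$ extends to the canonical extension of $V^\s$. It induces filtrations satisfying Griffiths transversality on the flat bundles $\ker Z$ and $\coker Z$ over $D_0$, and polarised variations of Hodge structure on the $\Gr_i$. These variations are constant, because their monodromy is trivial and $D_0$ is compact. If $p$ is the Hodge degree of the line $\Gr_1$, then $\Gr_{-1}$ has degree $p-1$.

In the flat bundle $\coker Z/\mathcal F^{p-1}\Gr_0$, we have $\mathcal F^p=\mathcal F^{p-1}$. By transversality this subbundle is flat, and it maps isomorphically onto $\Gr_1$. Hence $\beta$ takes its values in $\mathrm{Hom}(\Gr_1,\mathcal F^{p-1}\Gr_0)$, which forces $\mathcal F^{p-1}\Gr_0=\Gr_0$.

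In the preimage of $\mathcal F^{p+1}\Gr_0$ in $\ker Z$, we have $\mathcal F^{p+1}=\mathcal F^p$. This subbundle is a flat complement to $\Gr_{-1}$. Hence the values of $\beta'$ vanish on $\mathcal F^{p+1}\Gr_0$, which forces $\mathcal F^{p+1}\Gr_0=0$.

The Hodge degrees of $V^\s$ are therefore $p-1$ and $p$.
\end{proof}

\subsection{The topology of the curve}

\begin{lem}\label{lem:topology}
If the degree of $C$ is bounded, then so are its genus and its number of punctures.
\end{lem}

\begin{proof}
Bakker and Tsimerman \cite{BT} prove that $K_Y+(1-t)D$ is ample for $0<t<\frac{n+1}{2\pi}$. In particular $H=3L-D$ is ample. Let $\bar C$ be the closure in $Y$ of the image of $C$. The number of punctures is at most $D\bar C<3L\bar C$.

By Angehrn and Siu \cite{AS}, the system $|K_Y+bH|$, with $b=\binom{n+2}{2}$, defines an injective morphism. It maps $\bar C$ birationally onto a projective curve of degree at most $(3b+1)L\bar C$. This bounds the genus.
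\end{proof}

\subsection{The monodromy of the curve}

\begin{prop}\label{prop:cusped}
Suppose that $d$ and the degree of $C$ are bounded. Then a conjugate of $N$ in $G$ is commensurable to a group from a finite list.
\end{prop}

\begin{proof}
Remove a point from $C$, which does not change $N$. By Lemma \ref{lem:topology}, the group $\Pi=\pi_1(C)$ is now free of bounded rank. Lift $\Pi\to\G$ to a homomorphism $\rho:\Pi\to\tilde\G$. Its image is Zariski dense in $SL_{n+1}(\CC)$.

Let us first construct an integral local system. If $\lambda_0,\dots,\lambda_n$ are the eigenvalues of an element of $\tilde\G$, then $\lambda_i^{n+1}=\prod_j\lambda_i/\lambda_j$, and each factor is an algebraic integer of degree at most $md$. So the traces of $\rho$ are algebraic integers of bounded degree. The field $E$ that they generate is already generated by the traces of a bounded number of words, hence $[E:\QQ]$ is bounded. Let $\Lambda$ be the $\mathcal O_E$-span of $\rho(\Pi)$. By Burnside's theorem and the non-degeneracy of the trace form, $\Lambda$ is a free $\ZZ$-module of rank $(n+1)^2[E:\QQ]$. For the action of $\Pi$ by left multiplication,
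\[
\Lambda\otimes_\ZZ\CC\simeq\bigoplus_{\s:E\to\CC}(\rho^\s)^{\oplus(n+1)}.
\]

By Lemma \ref{lem:weight}, each $\rho^\s$ underlies a polarised complex variation on $C$ of types $(1,0)$ and $(0,1)$. Since both types occur, this variation is unique. The direct sum is therefore compatible with complex conjugation, and $\Lambda\otimes\RR$ is a polarisable real variation of weight one. All its flat endomorphisms have type $(0,0)$. Consequently its polarisations form a non-empty open subset of the space of $\Pi$-invariant alternating forms. This space is defined over $\QQ$, so there is an integral polarisation.

Thus $\Lambda$ is the homology of a polarised family of Abelian varieties $\mathcal J\to C$ of bounded dimension. By Zarhin's trick \cite{Zarhin}, the family $(\mathcal J\times\mathcal J^\vee)^4$ is principally polarised. Its dimension $g$ is bounded, and we may regard it as fixed. On an \'etale cover $C'\to C$ of bounded degree it acquires a level $3$ structure. We get a non-constant map
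\[
f:C'\to\mathcal A_{g,3},
\]
which is algebraic by Borel's theorem.

The Hodge line bundle is ample on the Satake compactification of $\mathcal A_{g,3}$. By Arakelov's inequality \cite{Faltings}, its degree on the completion of $C'$ is at most $\frac g2|\chi(C')|$, which is bounded. So the curve $f(C')$ belongs to finitely many algebraic families. After stratifying the bases, the normalisations of the members of each family form a topological fibration. It follows that the image $M\subset Sp_{2g}(\ZZ)$ of the fundamental group of the normalisation of $f(C')$ belongs to a finite list, up to conjugation. The image of $\pi_1(C')$ has finite index in $M$.

Let $M^\circ$ be the intersection of $M$ with the identity component of its Zariski closure. The representation $\rho$ is a constituent of the monodromy representation $\CC^{2g}$, and it stays irreducible on subgroups of finite index. So, on such a subgroup, it factors through one of the finitely many irreducible constituents of $\CC^{2g}$ under $M^\circ$. This leaves a finite list for $N$, up to commensurability and conjugation in $PGL_{n+1}(\CC)$. An element conjugating one Zariski dense subgroup of $G$ to another normalises $G$, and so lies in $G$ since $n\geq2$.
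\end{proof}

\section{The finiteness theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:degree}, $d$ is bounded. Replace $\G$ by the subgroup of Lemma \ref{lem:neat}, whose index $e$ is bounded. In the new quotient, the curves of degree at most $ec$ are Zariski dense. Let $N$ be the group of a covering family. By Propositions \ref{prop:compact} and \ref{prop:cusped}, there are finitely many possibilities for $N$ up to conjugation and commensurability. By Lemmas \ref{lem:normal} and \ref{lem:determine}, each of them determines the commensurability class of $\G$.
\end{proof}

For Theorem \ref{thm:B} we use the theorem of Miyaoka and Mori \cite{MM}, as stated in \cite[II.5.8]{KollarRC}. Let $W$ be a projective variety of dimension $n$, let $L$ be a nef divisor on $W$, and let $T$ be a curve in the smooth locus with $K_WT<0$. Then every point of $T$ lies on a rational curve $C$ with
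\[
LC\leq2n\,\frac{LT}{-K_WT}.
\]

\begin{proof}[Proof of Theorem \ref{thm:B}]
The cusps have codimension at least two in $X^*$, so $L=K_{X^*}+\Delta$. Let $T$ be the intersection of $n-1$ general members of a very ample multiple of $L$. It lies in the smooth locus of $X^*$, and
\[
-K_{X^*}T=\bigl(\delta(\G)-1\bigr)LT\geq\varepsilon\,LT.
\]
Hence a general point of $X$ lies on a curve of degree at most $2n/\varepsilon$, and Theorem \ref{thm:A} applies.
\end{proof}

\section{Incommensurable lattices with a common Zariski dense subgroup}

For a cusp $\xi$ of $\G$, let $U_\xi$ be the unipotent radical of its stabiliser in $G$. It is a Heisenberg group, and $\G\cap U_\xi$ is a lattice in it. The elements of the center of $U_\xi$ are called vertical translations.

\subsection{A lattice and one of its conjugates}

\begin{proof}[Proof of Theorem \ref{thm:C} (a)]
Suppose that $\G$ is arithmetic. As it is non-uniform, $F=\QQ$. If $\G\cap g\G g^{-1}$ is Zariski dense, then it acts absolutely irreducibly on $\lie$ and preserves the two $\QQ$-forms $\lie_\QQ$ and $\Ad(g)\lie_\QQ$. These are therefore proportional. Both are Lie subalgebras, so they are equal. Thus $g$ is rational and commensurates $\G$.

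Suppose now that $\G$ is non-arithmetic. For each cusp $\xi$, let $Z_\xi\in\mathfrak{su}(n,1)$ be the logarithm of a non-trivial vertical translation in $\G$. The $\QQ$-span of the $Z_\xi$ is $\G$-invariant, so it spans $\lie$ over $\RR$. If all the numbers $\tr(Z_\xi Z_{\xi'})$ were rational, this span would be a $\QQ$-form of $\lie$. We would have $F=\QQ$, and $\G$ would be arithmetic. So we can choose two cusps for which $s=\tr(Z_\xi Z_{\xi'})$ is irrational.

The elements $Z_\xi,Z_{\xi'}$ generate a copy of $\mathfrak{sl}_2(\RR)$. Let $u,w,g\in G$ be the images of
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
\begin{pmatrix}1&2/s\\0&1\end{pmatrix}
\]
under the homomorphism $SL_2(\RR)\to G$ for which $u=\exp Z_\xi$ and $w=\exp Z_{\xi'}$. The element $w^{-1}gw^{-1}$ is the image of $\left(\begin{smallmatrix}-1&2/s\\0&-1\end{smallmatrix}\right)$, so it commutes with $u$. This means that
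\[
g\,(w^{-1}uw)\,g^{-1}=wuw^{-1}.
\]
Moreover $g$ is central in $U_\xi$. Hence $\G\cap g\G g^{-1}$ contains $\G\cap U_\xi$ and the element $wuw^{-1}$, which does not fix $\xi$. Its Zariski closure contains two opposite horospherical subgroups, and so equals $G$.

If this intersection had finite index in $\G$, then $g$ would lie in the commensurator of $\G$, which is discrete by Margulis' theorem. But $u$ and $g$ generate a non-discrete group, since $s\notin\QQ$.
\end{proof}

\subsection{The orbifolds of weights $3$ and $6$}

Let $p\in\{3,6\}$, $\zeta=e^{2\pi i/p}$ and $\tau=-1+i\sqrt2$. Put $k=\QQ(\sqrt{-3})$ and $E=k(\tau)=k(\sqrt6)$. Hermitian forms are linear in the first variable. After rescaling the basis used in \cite[\S3]{DPP}, the group $\G_p=\mathcal S(p,\s_1)$ contains the reflections $R_j(z)=z+(\zeta-1)\la z,e_j\ra e_j$, where
\[
\la e_j,e_j\ra=1,\qquad\la e_2,e_1\ra=\la e_3,e_2\ra=\frac{\tau}{\zeta-1},\qquad\la e_1,e_3\ra=\frac{\zeta\tau}{\zeta-1}.
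\]
It is proved in \cite{DPP} that $\G_3$ and $\G_6$ are lattices, and that they represent two different classes among the $22$ listed there.

\begin{lem}\label{lem:triple}
There are unit vectors $a_1,a_2,a_3\in E^3$, whose reflections $S_1,S_2,S_3$ of multiplier $\zeta$ belong to $\G_p$, such that $\la a_2,a_1\ra=1$ and the Gram determinant is $-\theta$ with $\theta\in(3+\sqrt6)\,\QQ_{>0}$.
\end{lem}

\begin{proof}
Since $|\tau|^2=3$ and $\tau^3=5+i\sqrt2$, the Gram determinant of $(e_1,e_2,e_3)$ is
\[
1-\frac{9}{|\zeta-1|^2}+2\,\mathrm{Re}\,\frac{\zeta\tau^3}{(\zeta-1)^3}=
\begin{cases}-(3+\sqrt6)/9&\text{if }p=3,\\ -(3+\sqrt6)&\text{if }p=6.\end{cases}
\]
For $p=3$ we have $|\la e_2,e_1\ra|=1$, and it suffices to multiply $e_2$ by an element of $E$ of modulus one. For $p=6$, take $a_1=e_1$, $a_3=e_3$ and
\[
a_2=\zeta R_2R_3e_2=-\zeta^2(2e_2+\bar\tau e_3).
\]
Here $\zeta-1=\zeta^2$ and $\la e_3,e_1\ra=-\bar\tau/(\zeta-1)$, so $\la a_2,a_1\ra=\bar\tau^2-2\tau=1$. The determinant is multiplied by $4$.
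\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C} (b)]
The vector $x=a_2-a_1$ is isotropic and orthogonal to $a_1$. Computing the Gram determinant in the basis $(a_1,x,a_3)$ gives $\theta=|\la x,a_3\ra|^2$. So the isotropic vector $y=S_3x$ satisfies $\la y,x\ra=(\zeta-1)\theta$.

The Lie algebra of $U_x$ consists of the maps
\[
P_v=\la\cdot,v\ra x-\la\cdot,x\ra v,\qquad v\in x^\perp,
\]
and $P_x=0$. Let $x^*$ be the isotropic vector orthogonal to $a_1$ with $\la x^*,x\ra=1$. The $k$-span of $x,a_1,x^*$ defines a $\QQ$-structure on $U_x$, whose Lie algebra is $\mathfrak u_\QQ=\{P_v:\ v\in ka_1+kx\}$. This span is preserved by $S_1$ and $S_2$. The element $S_2S_1^{-1}$ lies in $U_x$ and is not vertical. Together with its conjugate by $S_1$, it generates a lattice of $U_x$ consisting of rational points. Hence every element of $\mathfrak u_\QQ$ has a non-zero integer multiple whose exponential is in $\G_p$. After conjugating by $S_3$, the same is true of
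\[
Q=\sqrt{-3}\,\la\cdot,y\ra y.
\]

Write $\la a_1,y\ra/\la x,y\ra=t_0+t_1\sqrt6$ with $t_0,t_1\in k$. Choose $\lambda\in k^*$ with $\lambda t_1\in\QQ$, and put $v=\lambda(a_1-t_0x)$ and $P=P_v\in\mathfrak u_\QQ$. The number $\la v,y\ra/\la x,y\ra$ is real. We may therefore subtract a real multiple of $x$ from $v$, without changing $P$, so that $v$ becomes orthogonal to $y$. The basis
\[
x'=|\lambda|\,x,\qquad v'=v/|\lambda|,\qquad y'=y/\la y,x'\ra
\]
has the antidiagonal Gram matrix with entries $1$. In this basis
\[
P=\begin{pmatrix}0&1&0\\0&0&-1\\0&0&0\end{pmatrix},\qquad
Q=\sqrt{-3}\,|\lambda|^2|\zeta-1|^2\theta^2\begin{pmatrix}0&0&0\\0&0&0\\1&0&0\end{pmatrix}.
\]

Identify the Hermitian spaces for $p=3$ and $p=6$ by means of these bases. The two matrices $P$ coincide. By Lemma \ref{lem:triple}, the two matrices $Q$ are rational multiples of each other. So $\G_3\cap\G_6$ contains $\exp(qP)$ and $\exp(qQ)$ for some integer $q>0$.

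It remains to see that $P$ and $Q$ generate $\mathfrak{su}(2,1)$. Consider the grading $\lie=\lie_{-2}\oplus\dots\oplus\lie_2$ by distance to the diagonal. We have $P\in\lie_1$ and $0\neq[P,Q]\in\lie_{-1}$. Moreover $[P,[P,Q]]$ is a non-zero real multiple of $i\,\mathrm{diag}(1,-2,1)$, which has no real eigenvector in the planes $\lie_{1}$ and $\lie_{-1}$. The subalgebra generated by $P$ and $Q$ thus contains these two planes, and they generate $\lie$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} U. Angehrn, Y.-T. Siu, Effective freeness and point separation for adjoint bundles, Invent. Math. 122 (1995).

\bibitem{BFMS} U. Bader, D. Fisher, N. Miller, M. Stover, Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds, Invent. Math. 233 (2023).

\bibitem{BT} B. Bakker, J. Tsimerman, The Kodaira dimension of complex hyperbolic manifolds with cusps, Compos. Math. 154 (2018).

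\bibitem{BU} G. Baldi, E. Ullmo, Special subvarieties of non-arithmetic ball quotients and Hodge theory, Ann. of Math. 197 (2023).

\bibitem{BCDT} M. Belolipetsky, G. Cosac, C. D\'oria, G. Teixeira Paula, Geometry and arithmetic of semi-arithmetic Fuchsian groups, J. Lond. Math. Soc. (2025).

\bibitem{BiS} I. Biringer, J. Souto, A finiteness theorem for hyperbolic $3$-manifolds, J. Lond. Math. Soc. 84 (2011).

\bibitem{BMR} B. Bowditch, C. Maclachlan, A. Reid, Arithmetic hyperbolic surface bundles, Math. Ann. 302 (1995).

\bibitem{Breuillard} E. Breuillard, A height gap theorem for finite subsets of $GL_d(\overline\QQ)$ and nonamenable subgroups, Ann. of Math. 174 (2011).

\bibitem{CLM} T. Cheetham-West, H. Lee, N. Miller, Finiteness of closed arithmetic hyperbolic surface bundles, arXiv:2609.28188.

\bibitem{Deligne} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

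\bibitem{DM} P. Deligne, G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986).

\bibitem{Deraux} M. Deraux, Non-arithmetic ball quotients from a configuration of elliptic curves in an Abelian surface, Comment. Math. Helv. 93 (2018).

\bibitem{Deraux3} M. Deraux, A new nonarithmetic lattice in $PU(3,1)$, Algebr. Geom. Topol. 20 (2020).

\bibitem{DPP} M. Deraux, J. R. Parker, J. Paupert, New nonarithmetic complex hyperbolic lattices II, Michigan Math. J. 70 (2021).

\bibitem{EG} H. Esnault, M. Groechenig, Cohomologically rigid local systems and integrality, Selecta Math. 24 (2018).

\bibitem{Faltings} G. Faltings, Arakelov's theorem for abelian varieties, Invent. Math. 73 (1983).

\bibitem{Fisher} D. Fisher, Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions, arXiv:2003.02956.

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado, J. Raimbault, Topological complexity of arithmetic locally symmetric spaces, preprint (2022).

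\bibitem{GS} P. Griffiths, W. Schmid, Locally homogeneous complex manifolds, Acta Math. 123 (1969).

\bibitem{GH} V. Gritsenko, K. Hulek, Uniruledness of orthogonal modular varieties, J. Algebraic Geom. 23 (2014).

\bibitem{GPS} M. Gromov, I. Piatetski-Shapiro, Non-arithmetic groups in Lobachevsky spaces, Publ. Math. IH\'ES 66 (1987).

\bibitem{KollarSh} J. Koll\'ar, Shafarevich maps and automorphic forms, Princeton University Press, 1995.

\bibitem{KollarRC} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem{KRR} V. Koziarz, C. Rito, X. Roulleau, The Bolza curve and some orbifold ball quotient surfaces, arXiv:1904.00793.

\bibitem{Ma} S. Ma, On the Kodaira dimension of orthogonal modular varieties, Invent. Math. 212 (2018).

\bibitem{Maeda} Y. Maeda, Reflective obstructions of unitary modular varieties, J. Algebra (2024).

\bibitem{MM} Y. Miyaoka, S. Mori, A numerical criterion for uniruledness, Ann. of Math. 124 (1986).

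\bibitem{Mok} N. Mok, Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume, in: Perspectives in analysis, geometry, and topology, Progr. Math. 296, Birkh\"auser, 2012.

\bibitem{Schmid} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).

\bibitem{Wang} H.-C. Wang, Topics on totally discontinuous groups, in: Symmetric spaces, Dekker, 1972.

\bibitem{Yu} C. Yu, A nonarithmetic lattice from a mirror in the Couwenberg--Heckman--Looijenga construction, arXiv:2611.00270.

\bibitem{Zarhin} Yu. G. Zarhin, A finiteness theorem for unpolarized Abelian varieties over number fields with prescribed places of bad reduction, Invent. Math. 79 (1985).

\end{thebibliography}

\end{document}
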